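\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\CI}{\mathcal C^\infty}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\FC}{F_{\mathrm C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

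\begin{document}
\title[Differential forms on subextremal Kerr--de Sitter space]{Asymptotics for Maxwell fields and differential forms on Kerr--de Sitter space in the full subextremal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every subextremal Kerr--de Sitter spacetime, solutions of Maxwell's equations, of the Hodge--de Rham equation and of the wave equation on differential forms converge exponentially fast to stationary states, all of which we compute in closed form. Hintz and Vasy proved such decay for very small angular momentum. The new ingredient is mode stability for Maxwell fields in the full subextremal range. At superradiant frequencies, this rests on the fact that the imaginary part of the spin one Teukolsky potential has a sign, which we play against the Teukolsky--Starobinsky identities. Hintz's recent mode stability theorem for scalar waves is used as an input.
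\end{abstract}

\maketitle

\section{Introduction}

An electromagnetic field on a Lorentzian $4$-manifold $(M,g)$ is a $2$-form $F$ with $dF=0$ and $\delta F=0$, where $\delta$ is the codifferential. It is thus a particular solution of the Hodge--de Rham equation $(d+\delta)u=0$, and hence of the wave equation
\[
  \Box u=0,\qquad \Box=d\delta+\delta d.
\]
Hintz and Vasy \cite[Theorem~1]{HV} determined the late time behavior for both equations, in all form degrees, on Kerr--de Sitter spacetimes whose angular momentum $a$ is very small. They argue by perturbation from $a=0$, and the required smallness is not quantified. In this paper, we remove the restriction on $a$.

Given a cosmological constant $\Lambda>0$, a mass $M_\bullet>0$ and $a\in\R$, put
\[
  \mu(r)=(r^2+a^2)\Bigl(1-\frac{\Lambda r^2}{3}\Bigr)-2M_\bullet r.
\]
The parameters are \emph{subextremal} if $\mu$ has four distinct real roots $r_-<r_C<r_e<r_c$. With $x=\cos\theta$ and
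\begin{gather*}
  b=1+\tfrac{\Lambda a^2}{3},\qquad \nu(x)=(1-x^2)\bigl(1+\tfrac{\Lambda a^2}{3}x^2\bigr),\qquad \rho^2=r^2+a^2x^2,\\
  \vartheta=dt-a(1-x^2)\,d\phi,\qquad \varpi=(r^2+a^2)\,d\phi-a\,dt,
\end{gather*}
the Kerr--de Sitter metric in the exterior region $r_e<r<r_c$ is\footnote{The signature is opposite to that in \cite{HV}. This only changes the sign of $\delta$, which is undone by multiplying $k$-forms by $i^k$.}
\[
  g=-\frac{\mu}{b^2\rho^2}\vartheta^2+\rho^2\Bigl(\frac{dr^2}{\mu}+\frac{dx^2}{\nu}\Bigr)+\frac{\nu}{b^2\rho^2}\varpi^2.
\]
It extends across the event horizon $r=r_e$ and the cosmological horizon $r=r_c$ to a spacetime $M=\R_{t_*}\times X$ with $X$ compact; see Section~\ref{SecSetup}.

The stationary states are built from the Coulomb field
\begin{equation}\label{EqF1}
  F_1=d\Bigl(\frac{r\vartheta}{\rho^2}\Bigr)=\frac{r^2-a^2x^2}{\rho^4}\,\vartheta\wedge dr+\frac{2arx}{\rho^4}\,dx\wedge\varpi
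\end{equation}
and from the $1$-forms
\begin{equation}\label{EqA}
  A_{q,\kappa}=q\frac{r\vartheta}{\rho^2}+c_1\,dt+\frac{\kappa r(r^2+a^2)+c_2}{\mu}\,dr-\frac{\kappa a^2x(1-x^2)}{\nu}\,dx,\qquad q,\kappa\in\C.
\end{equation}
Here $(c_1,c_2)$ is the unique solution of the two linear equations
\begin{equation}\label{EqMatch}
  \kappa r(r^2+a^2)+c_2=\pm b\bigl(qr+c_1(r^2+a^2)\bigr),
\end{equation}
imposed with the upper sign at $r=r_e$ and with the lower sign at $r=r_c$. We set
\begin{gather*}
  \cK^0=\la 1\ra,\quad \cK^1=\la A_{1,0},A_{0,1}\ra,\quad \cK^2=\la F_1,\star F_1\ra,\quad \cK^3=\star\cK^1,\quad \cK^4=\star\cK^0,\\
  \cK=\cK^0\oplus\dots\oplus\cK^4,\qquad \cH=\cK^0\oplus\cK^2\oplus\cK^4.
\end{gather*}

\begin{thmi}\label{ThmDecay}
  Let $(M,g)$ be any subextremal Kerr--de Sitter spacetime. There exists $\alpha>0$ such that every smooth differential form $u$ on $\{t_*\geq 0\}$ with $\Box u=0$ satisfies
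  \[
    u=u_\infty+\cO(e^{-\alpha t_*}),\qquad u_\infty\in\cK.
  \]
  The remainder estimate holds uniformly on $X$, with all derivatives, for the components in a stationary frame.

  If $(d+\delta)u=0$, then $u_\infty\in\cH$, so the parts of $u$ of degrees $1$ and $3$ tend to zero. In particular, a Maxwell field $F$ converges exponentially to the element of $\cK^2$ which has the same charges $\int_{\Sph^2}F$ and $\int_{\Sph^2}\star F$.
\end{thmi}

For the wave equation in degrees $0$ and $4$, this is a recent theorem of Hintz \cite{H26}, on which we rely. In degrees $1$, $2$ and $3$, and so for Maxwell's equations, it was to our knowledge known only for small $|a|$. The field $F_1$ appears in \cite{HV}, whereas the stationary $1$-forms are computed there only for $a=0$.

\subsection{Outline of the mode analysis}

We say that a smooth form $u$ on $M$ \emph{has frequency} $(\sigma,m)\in\C\times\Z$ if
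\[
  \cL_{\pa_t}u=-i\sigma u,\qquad \cL_{\pa_\phi}u=imu.
\]
If $\Box u=0$ for such a $u\neq 0$, then $\sigma$ is called a resonance. The existing microlocal theory expands waves into resonant states, up to exponentially decaying errors. Theorem~\ref{ThmDecay} is therefore a consequence of the following result.

\begin{thmi}\label{ThmModes}
  Let $(M,g)$ be any subextremal Kerr--de Sitter spacetime.
  \begin{enumerate}
  \item If $\Im\sigma\geq 0$ and $(\sigma,m)\neq(0,0)$, then $\Box u=0$ has no non-zero solution with frequency $(\sigma,m)$.
  \item The space of smooth axisymmetric solutions of $\Box u=0$ which are polynomial in $t_*$ equals $\cK$. Its subspace annihilated by $d+\delta$ equals $\cH$.
  \end{enumerate}
\end{thmi}

Thus $0$ is the only resonance in the closed upper half plane, and it is simple. The dimensions $1,2,2,2,1$ of the spaces $\cK^k$ are the ones which the cohomological formula of \cite[Theorem~2]{HV} gives for a static spacetime of the same topology.

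The main difficulty lies at real frequencies. There, a Maxwell field separates into solutions of the radial Teukolsky equation
\begin{equation}\label{EqIntroODE}
  P''+\Bigl(\frac{K^2}{\mu^2}-\frac{\lambda}{\mu}+iI\Bigr)P=0,\qquad I=\frac{2K'\mu-K\mu'}{\mu^2},
\end{equation}
where $K=b((r^2+a^2)\sigma-am)$ and $\lambda$ is an angular eigenvalue. The frequency is superradiant if $K$ changes sign between the horizons. In this case the energy fluxes through the two horizons have opposite signs, so energy conservation does not exclude modes.

We use instead that for superradiant frequencies, \emph{$I$ has no zero in $(r_e,r_c)$}. The function $W=\Im(P'\bar P)$ is then monotone, and for a mode it vanishes at one horizon. The corresponding function $\wt W$ for the Teukolsky--Starobinsky transform of $P$ is monotone too, and vanishes at the other horizon. It turns out that $W$ and $\wt W$ have the same sign. An algebraic identity, however, forces them to have opposite signs wherever $2K^2=\lambda\mu$. Such a point exists if $\lambda>0$, and we deduce this inequality from $|a|<r_e$. No integral transform is needed.

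Growing modes are then excluded by deforming the parameters to $a=0$. Finally, the zero resonance is computed using charges and exterior calculus.

\subsection{Previous and related work}

For slowly rotating Kerr--de Sitter black holes, exponential decay of scalar waves is due to Dyatlov \cite{Dy11}. Vasy \cite{Va} developed the general microlocal framework, and Hintz \cite{H17} supplied the estimates at the trapped set for tensors which are used in \cite{HV}. Petersen and Vasy \cite{PV25,PV24} obtained resonance expansions in the full subextremal range. Together with Hintz \cite{HPV}, they reduced the non-linear stability of these spacetimes to mode stability for the linearized Einstein equation.

On Kerr spacetimes, mode stability goes back to Whiting \cite{Wh}. It was extended to the real axis by Shlapentokh-Rothman \cite{SR} and by Andersson, Ma, Paganini and Whiting \cite{AMPW}. Andersson, H\"afner and Whiting \cite{AHW} analyzed the modes of the $1$-form wave operator, and our reduction to scalar and Maxwell modes in Lemma~\ref{LemmaReduce} is of the same kind as theirs. For Maxwell's equations in the full Kerr range, see Benomio and Teixeira da Costa \cite{BT}.

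For $\Lambda>0$, Casals and Teixeira da Costa \cite{CT} used hidden symmetries of the Teukolsky equation to exclude modes in part of the superradiant range; see also Hollands, Ishibashi and Zahn \cite{HIZ}. The work closest to ours is that of Hintz \cite{H26}, who proved scalar mode stability for all subextremal parameters and lists the case of non-zero integer spin as open. His proof constructs multipliers on either side of the zero of $K$. Our argument for spin one is different, since it depends on the term $iI$ in \eqref{EqIntroODE}, which has no scalar counterpart. We do not treat spin two, so the hypothesis of \cite{HPV} is not verified here. Further ideas taken from the literature are credited where they are used.

\subsection{Structure of the paper}

Section~\ref{SecSetup} fixes notation and states the results that we quote. Section~\ref{SecReal}, the core of the paper, classifies Maxwell fields with real frequency. We prove Theorem~\ref{ThmModes} in Section~\ref{SecRes} and Theorem~\ref{ThmDecay} in Section~\ref{SecDecay}.

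\section{Analytic setup}\label{SecSetup}

For subextremal parameters one has
\begin{equation}\label{EqRoots}
  r_-=-(r_C+r_e+r_c),\qquad r_C\geq 0,\qquad |a|<r_e.
\end{equation}
Moreover, the triples $(\Lambda,M_\bullet,|a|)$ are continuously parametrized by arbitrary $0\leq r_C<r_e<r_c$, with $a=0$ precisely when $r_C=0$. See \cite[\S2]{H26} for these elementary facts. In particular, all subextremal parameters can be joined to $a=0$ by a path of subextremal parameters.

Define coordinates $t_*,\phi_*$ by
\begin{equation}\label{EqStar}
  dt=dt_*+\frac{b(r^2+a^2)f}{\mu}\,dr,\qquad d\phi=d\phi_*+\frac{abf}{\mu}\,dr,
\end{equation}
where $f=f(r)$ is smooth, $f(r_e)=-1$ and $f(r_c)=1$. For small $\epsilon_0>0$, the metric is then smooth on
\[
  M=\R_{t_*}\times X,\qquad X=[r_e-\epsilon_0,r_c+\epsilon_0]\times\Sph^2.
\]
We choose $f$ so that $dt_*$ is timelike \cite[Remark~1.1]{PV25}. Along a path of parameters, we let $f$ and $\epsilon_0$ vary continuously and identify the manifolds $X$ by affine maps in $r$. We have $\pa_t=\pa_{t_*}$ and $\pa_\phi=\pa_{\phi_*}$. In terms of the smooth vector fields
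\[
  Y=b\bigl((r^2+a^2)\pa_t+a\pa_\phi\bigr),\qquad Z=b\bigl(a(1-x^2)\pa_t+\pa_\phi\bigr),
\]
the dual metric in the coordinates $(t,r,x,\phi)$ is given by
\begin{equation}\label{EqDual}
  \rho^2g^{-1}=\mu\pa_r^2-\mu^{-1}Y^2+\nu\pa_x^2+\nu^{-1}Z^2,
\end{equation}
and the volume density is $b^{-2}\rho^2|dt\,dr\,dx\,d\phi|$. Passing to starred coordinates replaces $\pa_r$ by $\pa_r-f\mu^{-1}Y$.

All forms are complex-valued. We shall often use the following consequence of Cartan's formula: a closed form of positive degree with frequency $(\sigma,m)\neq(0,0)$ is the differential of a form with the same frequency.

The first result that we quote concerns functions.

\begin{thm}[{Hintz \cite[Theorem~1.1]{H26}}]\label{ThmScalar}
  For subextremal parameters, the scalar wave equation on $M$ has no non-zero solution $e^{-i\sigma t_*}v$ with $v\in\CI(X)$, $\Im\sigma\geq 0$ and $\sigma\neq 0$. Every smooth solution which is polynomial in $t_*$ is constant.
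\end{thm}

The second is the Fredholm theory and resonance expansion for $\Box$. Let $H^s_m$ be the space of extendible $H^s$ sections $v$ of $\Lambda M|_{t_*=0}$ with $\cL_{\pa_\phi}v=imv$, and let $\wh\Box(\sigma)=e^{i\sigma t_*}\Box e^{-i\sigma t_*}$, acting on stationary forms.

\begin{prop}\label{PropMicro}
  The following holds for subextremal parameters.
  \begin{enumerate}
  \item Fix $m$ and a sufficiently large $s$. In $\Im\sigma>-1$,
  \[
    \wh\Box(\sigma)\colon\{v\in H^s_m\colon\wh\Box(0)v\in H_m^{s-1}\}\to H_m^{s-1}
  \]
  is an analytic family of Fredholm operators, invertible for $\Im\sigma\gg 1$, whose kernels consist of smooth sections. The estimate
  \begin{equation}\label{EqFred}
    \|v\|_{H^s}\leq C\bigl(\|\wh\Box(\sigma)v\|_{H^{s-1}}+\|v\|_{H^{s-1}}\bigr)
  \end{equation}
  holds locally uniformly in $\sigma$ and in the black hole parameters.
  \item There are $\alpha>0$ and a finite-dimensional space $\cE$ of smooth solutions of $\Box u=0$ on $M$ with the following properties. The space $\cE$ is invariant under the flows of $\pa_t$ and $\pa_\phi$, and the eigenvalues of $i\cL_{\pa_t}$ on it lie in $\Im\sigma\geq 0$. Every smooth solution on $\{t_*\geq 0\}$ differs from an element of $\cE$ by $\cO(e^{-\alpha t_*})$, with all derivatives.
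  \end{enumerate}
\end{prop}

\begin{proof}
  For scalar operators, these are \cite[Theorems~3.1 and 1.13]{PV24}, and the local uniformity is the stability of the estimates discussed in \cite[\S2.7]{Va}. Frequencies in \cite{PV24} refer to a Killing field $T=\pa_t+\Omega_0\pa_\phi$ with a suitable constant $\Omega_0$. On $H^s_m$ this merely shifts $\sigma$ by the real number $m\Omega_0$.

  The same results hold for principally scalar operators on tensor bundles, provided a bound on the subprincipal operator is satisfied at the trapped set $\Gamma$; see \cite{H17}, based on \cite{Dy16}, and the proof of \cite[Theorems~2.2 and 2.3]{HPV}. (At the horizons, lower order terms only affect how large $s$ must be. Part (1) does not involve $\Gamma$.) We check this bound for forms, using the triangular structure of parallel transport which is exploited in \cite{H17,HPV}.

  Since $\Box+\operatorname{tr}\nabla^2$ has order zero, the subprincipal operator of $\Box$ is $-i\nabla_{H_G}$. Here $H_G$ is the Hamilton vector field of the dual metric, and the connection is pulled back to $T^*M$. At points $\xi\in\Gamma$, the conserved quantity $\xi(T)$ is non-zero \cite[Theorem~1.4]{PV24}. It suffices to find, for each $\epsilon>0$, a positive definite inner product on the pullback of $\Lambda M$ to $\Gamma$, stationary and homogeneous of degree zero, such that
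  \[
    \bigl|H_G\|e\|^2\bigr|\leq C\epsilon|\xi(T)|\,\|e\|^2\quad\text{whenever }\nabla_{H_G}e=0,
  \]
  with $C$ independent of $\epsilon$. By taking exterior powers, we reduce to $1$-forms.

  The null covector $\eta=\xi/|\xi(T)|$ is parallel, hence so is the flag $\C\eta\subset\eta^\perp\subset\C T^*M$. Its three successive quotients carry parallel positive definite inner products, defined respectively by $\eta$, by $g$, and by pairing with $\eta$. Choose a stationary homogeneous splitting of the flag. The connection is then triangular, with metric diagonal blocks. The other blocks are $\cO(|\xi(T)|)$, because $\Gamma$ is compact modulo time translations and dilations. So $\|e\|^2=\epsilon^2|e_1|^2+|e_2|^2+\epsilon^{-2}|e_3|^2$ has the required property.
\end{proof}

By \eqref{EqFred} and Rellich's theorem, we have the following compactness property. Suppose that the parameters converge within the subextremal range, that $\sigma_j\to\sigma$ with $\Im\sigma>-1$, and that
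\begin{equation}\label{EqCompact}
  v_j\in H^s_m,\qquad \|v_j\|_{H^s}=1,\qquad \|\wh\Box_j(\sigma_j)v_j\|_{H^{s-1}}\to 0.
\end{equation}
Then a subsequence of $v_j$ converges in $H^{s-1}$ to a \emph{non-zero} smooth element of $\ker\wh\Box(\sigma)$.

Lastly, we recall why it is enough to study modes in the exterior region.

\begin{lemma}\label{LemmaUC}
  If $\Box u=0$, $u$ has frequency $(\sigma,m)$, and $u=0$ for $r_e<r<r_c$, then $u=0$ on $M$.
\end{lemma}

\begin{proof}
  Let $v$ be the vector of components of $u|_{t_*=0}$ in a stationary frame. On these components, $\pa_t$ and $\pa_\phi$ act as smooth matrices. By \eqref{EqDual}, in starred coordinates and beyond a horizon $r=r_h$, we therefore have $|\mu|\pa_r^2v+\Delta v=Rv$. Here $\Delta\geq 0$ is the Laplacian of a smooth metric on $\Sph^2$, and $R$ is a first order operator with smooth coefficients. Hence
  \[
    E(r)=\int_{\Sph^2}|\mu||\pa_rv|^2+|\nabla v|^2+|v|^2
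  \]
  satisfies $|E'|\leq C|r-r_h|^{-1}E$. As $E$ vanishes to infinite order at $r_h$, it vanishes identically.
\end{proof}

\section{Maxwell fields with real frequency}\label{SecReal}

Put $\zeta=r+iax$ and
\[
  \FC=\zeta^{-2}(\vartheta\wedge dr+i\,dx\wedge\varpi).
\]
By \eqref{EqStar}, $\FC$ has the same expression in starred coordinates, so it is smooth on $M$. It is an eigenform of $\star$, and $\Re\FC=F_1$. Thus $\cK^2=\la\FC,\overline{\FC}\ra$. The integral of $\FC$ over a sphere of constant $t_*$ and $r$, oriented by $dx\wedge d\phi_*$, is
\[
  2\pi i(r^2+a^2)\int_{-1}^1\zeta^{-2}\,dx=4\pi i.
\]
Consequently,
\begin{equation}\label{EqCharges}
  \cK^2\ni F\mapsto\Bigl(\int_{\Sph^2}F,\int_{\Sph^2}\star F\Bigr)\in\C^2\quad\text{is bijective,}
\end{equation}
and $\int_{\Sph^2}F=0$ holds precisely for the multiples of $F_1$. The goal of this section is:

\begin{thm}\label{ThmReal}
  Let $\sigma\in\R$. The space of Maxwell fields on $M$ with frequency $(\sigma,m)$ equals $\cK^2$ if $(\sigma,m)=(0,0)$, and is trivial otherwise.
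\end{thm}

\subsection{Separation of variables}

The separated equations are due to Teukolsky \cite{Te}, and to Khanal \cite{Kh} for $\Lambda>0$. We derive them here, since the normalization of the separation constant matters for us. In the exterior region, let
\[
  \ell_\pm=\pa_r\pm\mu^{-1}Y,\qquad n_\pm=\pa_x\pm i\nu^{-1}Z.
\]
These form a null frame away from the axis. One of the two eigenbundles of $\star$ on $2$-forms is given by
\begin{equation}\label{EqSD}
  F(\ell_+,n_-)=F(\ell_-,n_+)=0,\qquad \mu F(\ell_+,\ell_-)=\nu F(n_+,n_-),
\end{equation}
and the other is its complex conjugate. For $F$ satisfying \eqref{EqSD}, we put
\[
  \Psi_\pm=\bar\zeta^{-1}F(\mu\ell_\pm,\nu n_\pm),\qquad \chi=\zeta\bar\zeta^{-1}\mu F(\ell_+,\ell_-).
\]
For example, $\FC$ has $\Psi_\pm=0$ and $\chi=2b$.

\begin{lemma}\label{LemmaMaxwell}
  For $F$ as in \eqref{EqSD}, Maxwell's equations are equivalent to
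  \begin{equation}\label{EqFirstOrder}
    (\zeta\ell_\mp-1)\Psi_\pm=\pm\nu n_\pm\chi,\qquad (\zeta n_\mp-ia)\Psi_\pm=\mp\mu\ell_\pm\chi.
  \end{equation}
  They imply
  \begin{equation}\label{EqTeukolsky}
    (\mu\ell_\pm\ell_\mp+\nu n_\pm n_\mp\mp 2b\bar\zeta\pa_t)\Psi_\pm=0.
  \end{equation}
\end{lemma}

\begin{proof}
  Since $\star F$ is a constant multiple of $F$, Maxwell's equations reduce to $dF=0$. Both fields $\ell_\pm$ commute with both fields $n_\pm$. Using $Y-aZ=b\rho^2\pa_t$, we find
  \begin{align*}
    [\ell_+,\ell_-]&=\Bigl(\frac{\mu'}{\mu}-\frac{2r}{\rho^2}\Bigr)(\ell_+-\ell_-)-\frac{2iar\nu}{\mu\rho^2}(n_+-n_-),\\
    [n_+,n_-]&=\Bigl(\frac{\nu'}{\nu}-\frac{2a^2x}{\rho^2}\Bigr)(n_+-n_-)+\frac{2iax\mu}{\nu\rho^2}(\ell_+-\ell_-).
  \end{align*}
  With $\psi=\bar\zeta\Psi_+$ and $\varphi=\mu F(\ell_+,\ell_-)$, the equations $dF(\ell_+,\ell_-,n_+)=0$ and $dF(n_+,n_-,\ell_+)=0$ therefore read
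  \[
    \Bigl(\ell_--\frac{2r}{\rho^2}\Bigr)\psi=\nu\Bigl(n_++\frac{2iar}{\rho^2}\Bigr)\varphi,\qquad
    \Bigl(n_--\frac{2a^2x}{\rho^2}\Bigr)\psi=-\mu\Bigl(\ell_+-\frac{2iax}{\rho^2}\Bigr)\varphi.
  \]
  The zeroth order coefficients are, up to sign, the logarithmic derivatives of $\zeta\bar\zeta$ and $\zeta/\bar\zeta$. This gives \eqref{EqFirstOrder} with the upper signs.

  Now apply $\mu\ell_+$ to the first equation in \eqref{EqFirstOrder} and $\nu n_+$ to the second, and add. The terms containing $\chi$ cancel. Since
  \[
    \mu(\ell_--\ell_+)+ia\nu(n_--n_+)=-2(Y-aZ)=-2b\zeta\bar\zeta\pa_t,
  \]
  division by $\zeta$ gives \eqref{EqTeukolsky}. The lower signs follow from the isometry $(t,\phi)\mapsto(-t,-\phi)$, which exchanges the subscripts $\pm$ and changes the sign of $\chi$.
\end{proof}

In particular, $\FC$ is a Maxwell field (beyond the horizons too, where the same computation applies).

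Suppose now that $F$ has frequency $(\sigma,m)$, with $\sigma$ real. Let
\begin{gather*}
  K=b\bigl((r^2+a^2)\sigma-am\bigr),\qquad H=b\bigl(m-a\sigma(1-x^2)\bigr),\\
  D=\pa_r+\frac{iK}{\mu},\quad D^\dagger=\pa_r-\frac{iK}{\mu},\qquad L=\pa_x+\frac{H}{\nu},\quad L^\dagger=\pa_x-\frac{H}{\nu}.
\end{gather*}
Writing $\Psi_+=e^{-i\sigma t+im\phi}\Psi(r,x)$, equation \eqref{EqTeukolsky} becomes
\[
  (\mu D^\dagger D+iK')\Psi=\cA\Psi,\qquad \cA=-\nu L^\dagger L-H'.
\]
The equation for $\Psi_-$ is the same, with $(\sigma,m)$ replaced by $(-\sigma,-m)$ in $K$ and $H$.

Near the pole $x=\pm 1$, the field $\nu n_+$ is $e^{\pm i\phi}\sin\theta$ times a smooth vector field. It follows that $\Psi(r,\cdot)$ lies in
\[
  \cS_m=(1-x)^{p_+}(1+x)^{p_-}\CI([-1,1]),\qquad p_\pm=\tfrac12(1+|m\mp 1|).
\]
The operator $\cA$ is symmetric on $\cS_m\subset L^2(\nu^{-1}dx)$, and $\nu^{-1/2}\cA\nu^{1/2}$ is the restriction to one azimuthal mode of a symmetric elliptic operator on spin-weighted functions on $\Sph^2$. Hence $L^2(\nu^{-1}dx)$ has an orthonormal basis of real eigenfunctions $S\in\cS_m$, $\cA S=\lambda S$. The functions $\nu^{-1/2}S$ are the usual spin-weighted spheroidal harmonics; see \cite[\S3]{CT}. Each coefficient $P(r)=\int\Psi S\nu^{-1}dx$ solves
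\begin{equation}\label{EqRadial}
  \mu D^\dagger DP=(\lambda-iK')P,
\end{equation}
which upon expansion is \eqref{EqIntroODE}.

In starred coordinates, $\mu\ell_\pm=\mu\pa_r+(\pm 1-f)Y$. So $\Psi_\pm$ is smooth on $M$, with $\Psi_+=0$ at $r_c$ and $\Psi_-=0$ at $r_e$. Moreover, $e^{-i\sigma t_*+im\phi_*}=e^{-i\sigma t+im\phi}\exp(i\int fK/\mu)$. If $\Theta$ denotes a real primitive of $K/\mu$, the boundary conditions are thus
\begin{equation}\label{EqBC}
  P=e^{-i\Theta}v_1\ \text{ near }r_1,\qquad P=\mu e^{i\Theta}v_2\ \text{ near }r_2,
\end{equation}
with $v_j$ smooth up to $r_j$. Here $(r_1,r_2)=(r_e,r_c)$ for $\Psi_+$. For $\Psi_-$, where $K$ has the opposite sign, $(r_1,r_2)=(r_c,r_e)$.

\subsection{Bounds for the angular eigenvalues}

The Teukolsky--Starobinsky constant is
\begin{equation}\label{EqB}
\begin{split}
  B&=\lambda^2+4ab^2\sigma(m-a\sigma)\\
   &=\lambda^2+(K')^2-2KK''=\lambda^2-(H')^2+2HH''.
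\end{split}
\end{equation}
The first part of the next lemma, and its proof, are classical; see \cite{TP,Ch}.

\begin{lemma}\label{LemmaAngular}
  Let $\sigma\in\R$, and let $\lambda$ be an eigenvalue of $\cA$. Then
  \begin{enumerate}
  \item $B\geq 0$;
  \item $\lambda>0$ if $K$ vanishes at some point of $(r_e,r_c)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $S$ be a real eigenfunction. Near $x=\pm 1$ we have $H/\nu=-k/(x\mp 1)+\cO(1)$ with $k=\pm m/2$, and $p_\pm=\max(k,1-k)$. Thus $S\to 0$. Also $LS=\cO(|x\mp 1|^{|m|/2})$, where for $k>0$ one uses the cancellation of the leading term. If $m=0$, then $H$ vanishes at both poles. These facts show that all boundary terms below vanish.

  (1) Let $\wt S=\nu L^2S=-(\lambda+H')S+2HLS$. Using the eigenvalue equation, we compute
  \[
    L^\dagger\wt S=(H'-\lambda)LS-H''S,\qquad \nu(L^\dagger)^2\wt S=BS.
  \]
  Two integrations by parts then give
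  \[
    \int\wt S^2\,\frac{dx}{\nu}=\int(L^2S)\wt S\,dx=\int S(L^\dagger)^2\wt S\,dx=B\int S^2\,\frac{dx}{\nu}.
  \]

  (2) We start from
  \begin{equation}\label{EqForm}
    \int(LS)^2\,dx=\int(\lambda+H')S^2\,\frac{dx}{\nu}.
  \end{equation}
  If $\sigma=0$, then $H$ is constant. In this case $LS=0$ would make $S^2$ monotone, hence zero. So $\lambda>0$.

  Let now $\sigma\neq 0$ and $K(r_0)=0$ with $r_0\in(r_e,r_c)$. Then $a\neq 0$ and
  \[
    H=\frac{b\sigma}{a}(r_0^2+a^2x^2).
  \]
  Put $x_0=-\sgn(\sigma/a)\,r_0/|a|$, so $|x_0|>1$ by \eqref{EqRoots}. The function $y=(x-x_0)^{-1}$ is smooth on $[-1,1]$ and satisfies $y'+y^2=0$. Expanding the square and using \eqref{EqForm}, we obtain
  \[
    0\leq\int(LS-yS)^2\,dx=\int(\lambda+H'-2yH)S^2\,\frac{dx}{\nu}.
  \]
  But on $[-1,1]$,
  \[
    2yH-H'=\frac{2b\sigma}{a(x-x_0)}\,(r_0^2+a^2xx_0)>0,
  \]
  since $|a^2xx_0|\leq|a|r_0<r_0^2$. Therefore $\lambda>0$.
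\end{proof}

\subsection{Absence of solutions of the radial problem}

The next lemma restates the fact that $K^2/\mu$ has no critical point other than its zero. In this form it is known from the study of null geodesics, where it means that superradiant frequencies are not trapped; see \cite[\S2]{PV24}, and \cite{DRS} for Kerr. We include a short proof.

\begin{lemma}\label{LemmaSign}
  If $K\not\equiv 0$ vanishes at $r_0\in(r_e,r_c)$, then $I=\mu^{-2}(2K'\mu-K\mu')$ has no zero in $(r_e,r_c)$.
\end{lemma}

\begin{proof}
  The polynomial $K$ is a non-zero multiple of $r^2-r_0^2$. By \eqref{EqRoots},
  \[
    r_-<-r_0<r_C<r_e<r_0<r_c.
  \]
  For each $\tau>0$, the quartic $K^2-\tau\mu$ is positive at the four roots of $\mu$ and negative at $\pm r_0$. It thus has four distinct real roots, which must be simple. Hence $KI=(K^2/\mu)'$ is non-zero on $(r_e,r_c)\setminus\{r_0\}$. Finally, $I(r_0)=2K'(r_0)/\mu(r_0)\neq 0$.
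\end{proof}

We can now prove real mode stability for the Teukolsky equation of spin $\pm 1$.

\begin{prop}\label{PropRadial}
  Let $\sigma\in\R$, let $\lambda$ be an eigenvalue of $\cA$, and let $\{r_1,r_2\}=\{r_e,r_c\}$. Then every solution of \eqref{EqRadial} satisfying \eqref{EqBC} vanishes.
\end{prop}

\begin{proof}
  \textit{Step (1): the Teukolsky--Starobinsky identities.} Following \cite{TP,Ch}, define
  \begin{equation}\label{EqTS}
    \wt P=\mu D^2P=(\lambda-iK')P+2iKDP;
  \end{equation}
  the second equality uses $D=D^\dagger+2iK/\mu$. Differentiating and using \eqref{EqRadial} gives $D^\dagger\wt P=(\lambda+iK')DP-iK''P$. As $K'''=0$, this implies
  \begin{equation}\label{EqTS2}
    \mu DD^\dagger\wt P=(\lambda+iK')\wt P,\qquad 2iKD^\dagger\wt P=(\lambda+iK')\wt P-BP.
  \end{equation}
  The first of these is \eqref{EqIntroODE} with $-I$ in place of $I$. With
  \[
    h=\frac{K^2}{\mu}-\frac{\lambda}{2},
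  \]
  equation \eqref{EqTS} and the second equation in \eqref{EqTS2} become
  \begin{equation}\label{EqSystem}
    KP'=\Bigl(\frac{K'}{2}-ih\Bigr)P-\frac{i}{2}\wt P,\qquad
    K\wt P'=\Bigl(\frac{K'}{2}+ih\Bigr)\wt P+\frac{iB}{2}P.
  \end{equation}
  By \eqref{EqBC}, $\wt P=\mu e^{-i\Theta}v_1''$ near $r_1$. Thus
  \begin{equation}\label{EqSmall}
    P=\cO(\mu),\ P'=\cO(1)\ \text{ at }r_2,\qquad \wt P=\cO(\mu),\ \wt P'=\cO(1)\ \text{ at }r_1.
  \end{equation}

  \textit{Step (2): superradiant frequencies.} Suppose that $K\not\equiv 0$ and $K(r_0)=0$ with $r_0\in(r_e,r_c)$. Then $\lambda>0$ by Lemma~\ref{LemmaAngular}, and $B=\lambda^2+K'(r_0)^2>0$. Put
  \[
    W=\Im(P'\overline{P}),\qquad \wt W=\Im\bigl(\wt P'\overline{\wt P}\bigr).
  \]
  The second order equations give $W'=-I|P|^2$ and $\wt W'=I|\wt P|^2$. In view of \eqref{EqSmall},
  \begin{equation}\label{EqW}
    W(r)=\int_r^{r_2}I|P|^2,\qquad \wt W(r)=\int_{r_1}^r I|\wt P|^2.
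  \end{equation}
  On the other hand, \eqref{EqSystem} gives
  \[
    KW=-h|P|^2-\tfrac12\Re(\wt P\overline P),\qquad K\wt W=h|\wt P|^2+\tfrac{B}{2}\Re(\wt P\overline P),
  \]
  and therefore
  \begin{equation}\label{EqKey}
    K(BW+\wt W)=h\bigl(|\wt P|^2-B|P|^2\bigr).
  \end{equation}
  Now $h(r_0)=-\lambda/2<0$, while $h\to+\infty$ at the horizons. So $h(r_*)=0$ for some $r_*\in(r_e,r_c)$, and $K(r_*)\neq 0$. Evaluating \eqref{EqKey} at $r_*$, we find
  \[
    B\int_{r_*}^{r_2}I|P|^2+\int_{r_1}^{r_*}I|\wt P|^2=0.
  \]
  The two integrals are oriented in the same direction, and $I$ has a strict sign by Lemma~\ref{LemmaSign}. Hence $P$ vanishes between $r_*$ and $r_2$, and so everywhere.

  \textit{Step (3): the remaining frequencies.} Here the usual flux argument applies. Suppose first that $K$ has no zero in $(r_e,r_c)$. By \eqref{EqSystem}, $N=|\wt P|^2-B|P|^2$ satisfies $KN'=K'N$, so $N=JK$ for a constant $J$. Taking limits at the endpoints, we get from \eqref{EqBC} and \eqref{EqTS}
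  \begin{equation}\label{EqFlux}
    JK(r_1)=-B|v_1(r_1)|^2,\qquad JK(r_2)=4\bigl(K^2|\mu'+2iK|^2|v_2|^2\bigr)(r_2).
  \end{equation}
  At an endpoint $r_j$ with $K(r_j)\neq 0$, the indicial roots $-iK/\mu'$ and $1+iK/\mu'$ of \eqref{EqRadial} do not differ by an integer. At such an endpoint, $v_j(r_j)=0$ therefore implies $P=0$.

  If $K$ is non-zero at both endpoints, it has the same sign at both. Since $B\geq 0$, \eqref{EqFlux} forces $J=0$ and $v_2(r_2)=0$, so $P=0$.

  If $K(r_j)=0$ for one $j$, then $K'(r_j)\neq 0$, so $B>0$, and $K$ is non-zero at the other endpoint. The functions $K/\mu$ and $P$ are now smooth up to $r_j$. Then \eqref{EqRadial} gives $P(r_j)=0$, and $\wt P(r_j)=0$ by definition. Thus $N$ vanishes to second order at $r_j$, whence $J=0$. Applying \eqref{EqFlux} at the other endpoint, we again obtain $P=0$.

  Finally, let $K\equiv 0$. Then $P$ is smooth on $[r_e,r_c]$, and $\mu P''=\lambda P$ with $\lambda>0$ by Lemma~\ref{LemmaAngular}. So $P$ vanishes at both endpoints, and integration by parts gives $\int|P'|^2+\lambda\mu^{-1}|P|^2\,dr=0$.
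\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmReal}]
  The projections of a Maxwell field to the eigenbundles of $\star$ are Maxwell fields, and complex conjugation changes a real frequency $(\sigma,m)$ to $(-\sigma,-m)$. We may therefore assume \eqref{EqSD}. By Proposition~\ref{PropRadial} and the completeness of the angular eigenfunctions, $\Psi_\pm=0$ in the exterior region. By \eqref{EqFirstOrder}, $\chi$ is constant, so $F=c\FC$ there. Unless $(\sigma,m)=(0,0)$, we must have $c=0$. Lemma~\ref{LemmaUC} extends the identity $F=c\FC$ to $M$.
\end{proof}

\section{Resonances in the closed upper half plane}\label{SecRes}

We first reduce the wave equation on forms to Maxwell's equations.

\begin{lemma}\label{LemmaReduce}
  Let $\Im\sigma\geq 0$ and $(\sigma,m)\neq(0,0)$. If all Maxwell fields with frequency $(\sigma,m)$ vanish, then so do all solutions of $\Box u=0$ with this frequency.
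\end{lemma}

\begin{proof}
  We may assume that $u$ has pure degree $k$. The case $k=0$ follows from Theorem~\ref{ThmScalar}. If $k=1$, then $\delta u=0$ by the case $k=0$. Hence $du$ is a Maxwell field, so $du=0$. Then $u=dw$ for a function $w$ with frequency $(\sigma,m)$, and $\Box w=\delta u=0$ gives $w=0$. The cases $k=3,4$ follow by applying $\star$. If $k=2$, then $\delta u$ and $du$ vanish by the cases $k=1,3$, so $u$ is a Maxwell field.
\end{proof}

\subsection{A bound for the frequencies of growing modes}

The following energy estimate will keep resonances from escaping to infinity when the parameters vary.

\begin{lemma}\label{LemmaBound}
  Suppose $F\neq 0$ is a Maxwell field with frequency $(\sigma,m)$, and $\gamma=\Im\sigma>0$. Then $a\neq 0$ and $|\sigma|\leq C(1+|m|)$, where $C$ is locally uniform in the parameters.
\end{lemma}

\begin{proof}
  We work in the exterior region, in the coordinates $(t,r,x,\phi)$. Let $|\cdot|$ be the Euclidean norm of the components of a tensor in the orthonormal frame
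  \[
    e_0=\frac{Y}{\rho\sqrt\mu},\quad e_1=\frac{\sqrt\mu}{\rho}\pa_r,\quad e_2=\frac{\sqrt\nu}{\rho}\pa_x,\quad e_3=\frac{Z}{\rho\sqrt\nu}.
  \]
  Let $V=\pa_t+\Omega(r)\pa_\phi$ with $\Omega=a/(r^2+a^2)$; this is a positive multiple of $e_0$. With constants depending only on the parameters,
  \[
    |V|\sim|dr|\sim\mu^{1/2},\qquad |dt|\sim\mu^{-1/2},\qquad |\pa_\phi|\lesssim 1.
  \]
  The fields $\sqrt\mu\,e_0$, $\sqrt\mu\,e_1$, $e_0\wedge e_1$, $e_2$, $e_3$ are bounded in a smooth stationary frame on $M$. On $\{t=0\}$, \eqref{EqStar} gives $e^{\gamma t_*}=\cO(\mu^\epsilon)$ for some $\epsilon>0$. Hence $|F|=\cO(\mu^{-1/2+\epsilon})$ there. Write
  \[
    \la w\ra(r)=\int_{\Sph^2}w|_{t=0}\,\rho^2\,dx\,d\phi,\qquad E=\int_{r_e}^{r_c}\la|F|^2\ra\,dr.
  \]
  Then $E<\infty$, and $E>0$ by Lemma~\ref{LemmaUC}. A vector field $j$ with $\cL_{\pa_t}j=2\gamma j$ satisfies
  \begin{equation}\label{EqDiv}
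    \pa_r\la j^r\ra+2\gamma\la j^t\ra=\la\dv j\ra.
  \end{equation}

  Let $Q$ be the sum of the stress-energy tensors of $\Re F$ and $\Im F$. It is divergence free, and $|Q(e_0,e_3)|\leq Q(e_0,e_0)\sim|F|^2$. From $\mu\leq r^2+a^2$ and $|a|<r$ we get $dt(e_3)^2\leq\frac12dt(e_0)^2$, so that $-Q(\nabla t,V)\gtrsim|F|^2$. We apply \eqref{EqDiv} to the vector field dual to $Q(\cdot,V)$. Its divergence is $\Omega'Q(\nabla r,\pa_\phi)$, and its $r$-component is $\cO(\mu|F|^2)$, which tends to $0$ at the horizons. Integrating in $r$ gives
  \begin{equation}\label{EqEnergy}
    \gamma E\lesssim\int_{r_e}^{r_c}\bigl|\Omega'\la Q(\nabla r,\pa_\phi)\ra\bigr|\,dr.
  \end{equation}
  In particular, $a\neq 0$.

  To bound $\sigma$, we may assume $|\sigma|\geq 1+2|m|\max|\Omega|$. Then $\varsigma=\sigma-m\Omega(r)$ satisfies $|\varsigma|\geq|\sigma|/2$. Write $F=dA$, where $A$ has frequency $(\sigma,m)$. Subtracting $d(i\varsigma^{-1}A(V))$ from $A$, we arrange $A(V)=0$. Then
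  \[
    \iota_VF=\cL_VA=-i\varsigma A+\Omega'A_\phi\,dr,\qquad A_\phi=A(\pa_\phi).
  \]
  Evaluating this on $\pa_\phi$ bounds $A_\phi$, and then the identity itself gives
  \[
    |A|\lesssim|\sigma|^{-1}\mu^{1/2}|F|.
  \]
  Consider the vector fields
  \[
    j_1^\alpha=\Im\bigl(A_\beta\bar F^{\alpha\beta}\bigr),\qquad j_2^\beta=\Re\bigl(A_\phi\bar F^{r\beta}\bigr).
  \]
  Both satisfy $|j^t|\lesssim|\sigma|^{-1}|F|^2$. Maxwell's equations give $\dv j_1=0$, and $j_1^r\to 0$ at the horizons. Also $j_2^r=0$. Hence \eqref{EqDiv} yields
  \[
    \sup_r|\la j_1^r\ra|+\int_{r_e}^{r_c}|\la\dv j_2\ra|\,dr\lesssim\frac{\gamma E}{|\sigma|}.
  \]
  Since $\iota_{\pa_\phi}F=imA-dA_\phi$ and $dr(\pa_\phi)=0$, we have
  \[
    Q(\nabla r,\pa_\phi)=\Re\bigl((imA_\beta-\pa_\beta A_\phi)\bar F^{r\beta}\bigr)=-mj_1^r-\dv j_2.
  \]
  Inserting this into \eqref{EqEnergy} gives $\gamma E\lesssim(1+|m|)|\sigma|^{-1}\gamma E$, which proves the claim.
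\end{proof}

\subsection{Absence of non-zero resonances}

We use a continuity argument in the parameters. This strategy goes back to Hartle and Wilkins \cite{HW}, and is also the one followed in \cite{H26}.

\begin{proof}[Proof of Theorem~\ref{ThmModes}(1)]
  For real $\sigma$, combine Theorem~\ref{ThmReal} and Lemma~\ref{LemmaReduce}. To treat $\Im\sigma>0$, fix $m$ and a path of subextremal parameters, indexed by $\tau\in[0,1]$, which starts at $a=0$ and ends at the given parameters. Let $U$ be the set of $\tau$ for which $\wh\Box_\tau(\sigma)$ has a non-trivial kernel in $H^s_m$ for some $\sigma$ with $\Im\sigma>0$. By Lemmas~\ref{LemmaReduce} and \ref{LemmaBound}, $0\notin U$. It thus suffices to show that $U$ is closed and open.

  Let $U\ni\tau_j\to\tau$. By Lemma~\ref{LemmaReduce}, there are non-zero Maxwell fields $F^{(j)}$ with frequencies $(\sigma_j,m)$, $\Im\sigma_j>0$. By Lemma~\ref{LemmaBound}, we may assume $\sigma_j\to\sigma$. Normalizing as in \eqref{EqCompact} and passing to a subsequence, we obtain a non-zero limit $F$. This is a Maxwell field with frequency $(\sigma,m)$ for the parameter $\tau$. As $\sigma_j\neq 0$, both $F^{(j)}$ and its Hodge dual are exact. For large $s$ the convergence is uniform on $\{t_*=0\}$, so both charges of $F$ vanish. By Theorem~\ref{ThmReal} and \eqref{EqCharges}, $\sigma$ cannot be real. Hence $\tau\in U$.

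  Next, let $\tau\in U$, with $\wh\Box_\tau(\sigma_0)v=0$, $v\neq 0$, $\Im\sigma_0>0$. By the analytic Fredholm theorem, there is a closed disc around $\sigma_0$, contained in $\Im\sigma>0$, on whose boundary $\wh\Box_\tau(\sigma)$ is injective. Suppose that $\tau_j\to\tau$ with $\tau_j\notin U$. The operators $\wh\Box_{\tau_j}(\sigma)$ have index $0$, so their inverses $H^{s-1}_m\to H^s_m$ exist and are holomorphic near the disc. On its boundary they are bounded uniformly in $j$, since otherwise \eqref{EqCompact} would produce a kernel of $\wh\Box_\tau(\sigma)$ there. By the maximum principle, they are uniformly bounded at $\sigma_0$. As $v$ is smooth, this gives
  \[
    \|v\|_{H^s}\leq C\|\wh\Box_{\tau_j}(\sigma_0)v\|_{H^{s-1}}\to 0,
  \]
  a contradiction. So $U$ is open.
\end{proof}

\subsection{Structure of the zero resonance}

We begin by checking the explicit $1$-forms.

\begin{lemma}\label{LemmaA}
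  The form $A_{q,\kappa}$ is smooth on $M$ and depends linearly on $(q,\kappa)$. It satisfies $dA_{q,\kappa}=qF_1$ and $\delta A_{q,\kappa}=-3\kappa$, and hence $\Box A_{q,\kappa}=0$.
\end{lemma}

\begin{proof}
  The determinant of the system \eqref{EqMatch} for $(c_1,c_2)$ is $\pm b(r_e^2+r_c^2+2a^2)\neq 0$. In starred coordinates, the only possibly singular term of \eqref{EqA} is
  \[
    \Bigl(bf\bigl(qr+c_1(r^2+a^2)\bigr)+\kappa r(r^2+a^2)+c_2\Bigr)\frac{dr}{\mu},
  \]
  and \eqref{EqMatch} says that the bracket vanishes at both horizons. The last three terms of \eqref{EqA} are closed, which gives the formula for $dA_{q,\kappa}$. The first two terms are divergence free, since their duals are combinations of $\pa_t$ and $\pa_\phi$ with coefficients depending only on $r$ and $x$. By \eqref{EqDual}, the divergence of the remaining two is
  \[
    \kappa\rho^{-2}\bigl(\pa_r(r^3+a^2r)-a^2\pa_x(x-x^3)\bigr)=3\kappa.\qedhere
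  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmModes}(2)]
  Let $\cG^k$ be the space of smooth axisymmetric $k$-forms annihilated by $\Box$ and by some power of $\cL_{\pa_t}$. The operators $d$, $\delta$ and $\star$ preserve $\bigoplus\cG^k$. We have $\cK^k\subset\cG^k$, with equality for $k=0,4$ by Theorem~\ref{ThmScalar}.

  \textit{Step (1): Maxwell fields in $\cG^2$.} Suppose that such a field $F$ is not stationary, and let $n\geq 1$ be maximal with $\cL_{\pa_t}^nF\neq 0$. Then $\cL_{\pa_t}^nF\in\cK^2$ by Theorem~\ref{ThmReal}. By Cartan's formula, this form and its Hodge dual are exact, contradicting \eqref{EqCharges}. So $F$ is stationary, and $F\in\cK^2$.

  \textit{Step (2): degrees $1$ and $3$.} Let $u\in\cG^1$. Then $\delta u\in\cG^0$ is a constant, say $-3\kappa$. Thus $\delta du=0$, and $du\in\cK^2$ by Step (1). Being exact, $du=qF_1$ for some $q$. By Lemma~\ref{LemmaA}, $u-A_{q,\kappa}$ is closed and coclosed. Since $M$ is simply connected, it equals $dw$ for a function $w$ with $\Box w=0$. Some derivative $\pa_t^nw$ is constant, so $w$ is polynomial in $t_*$. By Theorem~\ref{ThmScalar}, $w$ is constant. This proves $\cG^1=\cK^1$, and hence $\cG^3=\cK^3$.

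  \textit{Step (3): $d+\delta$ is injective on $\cK^1\oplus\cK^3$.} Suppose $(d+\delta)(A_{q,\kappa}+\star A_{q',\kappa'})=0$. The parts of degrees $0$ and $4$ give $\kappa=\kappa'=0$. The part of degree $2$ reads $qF_1\pm q'\star F_1=0$, so $q=q'=0$.

  \textit{Step (4): degree $2$.} If $u\in\cG^2$, then $(d+\delta)u$ lies in $\cK^1\oplus\cK^3$ by Step (2), and is annihilated by $d+\delta$. By Step (3) it vanishes. So $u$ is a Maxwell field, and $u\in\cK^2$ by Step (1).

  We have shown that $\bigoplus\cG^k=\cK$. Since $d+\delta$ annihilates $\cH$, Step (3) also shows that its kernel in $\cK$ equals $\cH$.
\end{proof}

\section{Asymptotics of waves}\label{SecDecay}

It remains to insert Theorem~\ref{ThmModes} into the resonance expansion.

\begin{proof}[Proof of Theorem~\ref{ThmDecay}]
  Let $\alpha$ and $\cE$ be as in Proposition~\ref{PropMicro}(2). Decompose $\cE$ into azimuthal modes, and these into generalized eigenspaces of $i\cL_{\pa_t}$. Each non-trivial summand contains a non-zero solution with some frequency $(\sigma,m)$, $\Im\sigma\geq 0$. By Theorem~\ref{ThmModes}(1), only $(\sigma,m)=(0,0)$ occurs. By Theorem~\ref{ThmModes}(2), $\cE\subset\cK$. This proves the statement for $\Box$.

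  If $(d+\delta)u=0$, then $\Box u=0$, so the expansion applies to $u$. The form $(d+\delta)u_\infty=(d+\delta)(u_\infty-u)$ is stationary and decays, so it vanishes. Thus $u_\infty\in\cH$. Finally, the two charges of a Maxwell field are independent of $t_*$ by Stokes' theorem, and they determine the limit by \eqref{EqCharges}.
\end{proof}

\end{document}
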